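\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[The Green Kernel and the Martin Boundary of Sol]{Asymptotics for the Green Kernel and the Martin Boundary of Sol-Type Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
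We find the asymptotic behaviour at infinity, uniformly in all directions, of the Green kernel of Thurston's geometry Sol, for every left-invariant metric and every spectral parameter up to and including the bottom of the spectrum. We do the same for the groups $\Sol(p,q)$ with vertical drift, and for their analogues built from two stratified groups. From this we deduce the full Martin compactification of all these spaces.

\section{Introduction}

The Martin compactification of a manifold records how quotients of Green kernels behave at infinity. It is known for simply connected manifolds of pinched negative curvature \cite{AS,An}, for homogeneous ones also at the bottom of the spectrum \cite{DHU}, for symmetric spaces \cite{GJT}, and for the resolvent of the sub-Laplacian on the Heisenberg group \cite{HM}. The simplest example of a different nature is Sol, that is, $\R^3$ with the metric $e^{-2z}\mathrm{d}x_1^2+e^{2z}\mathrm{d}x_2^2+\mathrm{d}z^2$. It is a unimodular amenable group of exponential growth, and it carries nonconstant positive harmonic functions but no nonconstant bounded ones (see \cite{LS,BSW}).

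Brofferio, Salvatori and Woess \cite{BSW} found all minimal positive eigenfunctions of the Laplacian with vertical drift on Sol and on its deformations $\Sol(p,q)$. Their result does not say which sequences converge to which minimal functions, nor what the other boundary points are. For the discrete relatives of Sol, the Diestel--Leader graphs, these questions were answered by Brofferio and Woess \cite{BW}, who used the fact that a path in a tree cannot avoid the vertices lying between its endpoints; see also the survey \cite{Wo}. As far as we know, both the asymptotics of the Green kernel of Sol and its full Martin compactification have remained open. We determine them here.

The space Sol projects onto two hyperbolic planes, and our main result, Theorem~\ref{thm:main}, says that its Green kernel factors at infinity as
\[
G\sim\Lambda\,Q_1Q_2 .
\]
Here $Q_j$ is a convolution of two Poisson kernels of the $j$-th plane, and $\Lambda$ is an elementary function. For example, let $d_1$ and $d_2$ be the distances from the origin of the two projections of $g=(x_1,x_2,z)$. When both tend to infinity, the Green kernel of the Laplace--Beltrami operator of Sol satisfies
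\begin{equation}\label{eq:sol}
G(o,g)\sim\frac{d_1d_2+z^2}{(d_1+d_2)^3}\,e^{-(d_1+d_2)/2}.
\end{equation}
The Martin boundary of Sol turns out to be the union of two closed discs which touch at one boundary point. Off the spectrum, it is the union of two closed discs glued along a radius.

Section~\ref{sec:prel} introduces the groups and collects the facts we need on heat kernels and Bessel functions. Section~\ref{sec:one} treats a single hyperbolic factor and its kernel $Q$. In Section~\ref{sec:two} we prove the asymptotic formula, first for the standard sub-Laplacian of a Sol-type group and then for an arbitrary left-invariant metric on $\Sol(p,q)$. Section~\ref{sec:martin} derives the Martin compactification.

The method comes from the work of Bruno and Calzi \cite{BC} on H-type groups, which builds on Gaveau \cite{Ga} and on Hueber and M\"uller \cite{HM}. There the kernel is an oscillatory integral in a frequency variable. Near the centre of the group the contour is moved across a pole, and the residue is expanded in Bessel functions, uniformly in the remaining parameters. In our case there are two frequency variables and the singularities are branch points, so the residue is replaced by a double jump across two cuts. We compute this jump exactly (Lemma~\ref{lem:jump}) by iterating a classical Wronskian identity of Sturm--Liouville theory, and this accounts for all the cancellation in the integral. Conditioning on the vertical motion, as in \eqref{eq:green}, is a standard device on solvable groups \cite{DHU,BSW}, and the shape of the compactification was suggested by \cite{BW}.

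\section{Preliminaries}\label{sec:prel}

The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Sol-type Groups}
Let $N$ be a nontrivial stratified group, for instance $\R^n$ or an H-type group. We write $e$ for its identity, $\delta_r$ for its dilations, $D$ for its homogeneous dimension, $|\cdot|$ for its Carnot--Carath\'eodory norm, $\Lc\geq0$ for its sub-Laplacian and $h_s$ for its heat kernel. Thus $h_s(x)=h_s(x^{-1})>0$ and $h_{r^2s}(\delta_rx)=r^{-D}h_s(x)$. Moreover $h_s(x)$ is holomorphic in $\Re s>0$, and
\begin{equation}\label{eq:gauss}
|h_s(x)|\leq C|s|^{-D/2}e^{-c|x|^2/|s|},\qquad |\arg s|\leq 3\pi/8 ;
\end{equation}
see \cite[Chapter IV]{VSC} for real $s$, and \cite[\S3.4]{Da} for the passage to complex $s$.

Take two such groups $N_1,N_2$ and two numbers $p,q>0$. The \emph{Sol-type group} $S$ is $N_1\times N_2\times\R$ with the product
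\[
(x_1,x_2,z)(x_1',x_2',z')=(x_1\,\delta_{e^{pz}}x_1',\;x_2\,\delta_{e^{-qz}}x_2',\;z+z')
\]
and identity $o$. The operator
\[
\Delta=\partial_z^2-e^{2pz}\Lc_1-e^{-2qz}\Lc_2
\]
is left-invariant, and symmetric with respect to $\mathrm{d}x_1\,\mathrm{d}x_2\,\mathrm{d}z$. If $N_1=N_2=\R$, then $S=\Sol(p,q)$, whose standard metric has Laplace--Beltrami operator $\Delta+(q-p)\partial_z$. Sol itself is $\Sol(1,1)$.

For a drift $a\in\R$ and an eigenvalue $\lambda\geq-a^2$ we have
\[
\Delta+2a\partial_z-\lambda=e^{-az}(\Delta-\kappa^2)e^{az},\qquad\kappa=\sqrt{\lambda+a^2}.
\]
Since $S$ is amenable, this is the whole range in which positive eigenfunctions exist. The conjugation does not affect the Martin compactification. We therefore fix $\kappa\geq0$ and study $\Delta-\kappa^2$; the bottom of the spectrum is $\kappa=0$.

\subsection{The Green Kernel}
For $g=(x_1,x_2,z)$ and $g'=(x_1',x_2',z')$ put $y_j=(x_j')^{-1}x_j$. Let $G(g',g)$ be the minimal Green kernel of $\kappa^2-\Delta$. It exists also for $\kappa=0$, because $\Delta$ has nonconstant positive harmonic functions (Section~\ref{sec:one}). It is symmetric, and off the diagonal it solves $\Delta f=\kappa^2f$ in each variable.

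Let $\mathbb{W}^T$ be the Wiener measure for $\partial_z^2$ on the paths $Z\colon[0,T]\to\R$ from $z'$ to $z$, with total mass $(4\pi T)^{-1/2}e^{-(z-z')^2/4T}$. Put $\mathbb{W}=\int_0^\infty e^{-\kappa^2T}\,\mathbb{W}^T\dd T$. Given the vertical motion, the two horizontal components of the diffusion are independent time-changed Brownian motions. Hence
\begin{equation}\label{eq:green}
G(g',g)=\int h^1_A(y_1)\,h^2_B(y_2)\dd\mathbb{W},\qquad A=\int_0^Te^{2pZ},\quad B=\int_0^Te^{-2qZ}.
\end{equation}
We use this only for $y_1,y_2\neq e$, where the right-hand side is continuous by \eqref{eq:contour} below.

The next lemma follows from Bony's Harnack inequality for solutions and their derivatives \cite{Bo}, together with left invariance.

\begin{lemma}\label{lem:harnack}
Let $\mathcal U$ be a neighbourhood of $o$. Then $f(gk)/f(g)\to1$ as $k\to o$, uniformly over all $g\in S$ and all positive solutions $f$ of $\Delta f=\kappa^2f$ on $g\,\mathcal U$.
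\end{lemma}

By symmetry we may assume $z\geq z'$ when estimating $G$. For a constant $b>0$, consider the condition
\begin{equation}\label{eq:cond}
|y_1|\geq e^{p(z-b)},\qquad|y_2|\geq e^{-q(z'+b)}.
\end{equation}
We distinguish three ways in which $(g')^{-1}g$ may tend to infinity:
\begin{itemize}
\item[\textbf{I.}] \eqref{eq:cond} holds and $\kappa>0$;
\item[\textbf{II.}] \eqref{eq:cond} holds and $\kappa=0$;
\item[\textbf{III.}] \eqref{eq:cond} fails.
\end{itemize}
The first two require a change of contour. The third follows from them and Lemma~\ref{lem:harnack}.

\subsection{Contour Integrals and Bessel Functions}
Let $\gamma$ be the contour which runs along two rays from $\infty e^{-i\pi/4}$ to $0$ and then to $\infty e^{i\pi/4}$.

\begin{lemma}\label{lem:res}
Let $x\in N$ with $|x|=1$. The function $r(\alpha)=\int_0^\infty e^{\alpha s}h_s(x)\dd s$, $\alpha<0$, extends holomorphically to the sector $|\arg(-\alpha)|\leq3\pi/4$. There
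\[
|r(\alpha)|\leq C|\alpha|^{-1/2}e^{-c|\alpha|^{1/2}},
\]
uniformly in $x$. Moreover $h_A(x)=\frac1{2\pi i}\int_\gamma e^{-\alpha A}r(\alpha)\dd\alpha$ for every $A>0$.
\end{lemma}

\begin{proof}
Integrate along the ray $\arg s=-\frac12\arg(-\alpha)$. Since $D\geq1$, estimate \eqref{eq:gauss} bounds the integral by $C\int_0^\infty s^{-1/2}e^{-c|\alpha|s-c/s}\dd s$, which gives the stated bound. The last formula is Laplace inversion, with the vertical line deformed into $\gamma$.
\end{proof}

Given $p>0$, put $\nu=\kappa/p$ and normalise the modified Bessel functions as
\[
\Ic(\zeta)=\Gamma(1+\nu)(\zeta/2)^{-\nu}I_\nu(\zeta),\qquad
\Kc(\zeta)=\frac{(\zeta/2)^\nu K_\nu(\zeta)}{p\,\Gamma(1+\nu)},\qquad\Re\zeta\geq0,\ \zeta\neq0 .
\]
We need the following standard facts \cite[\S\S10.25--10.40]{DLMF}.
\begin{itemize}
\item[(B1)] $|\Ic(\zeta)|\leq C(1+|\zeta|)^{-\nu-\frac12}e^{\Re\zeta}$ and $|\Kc(\zeta)|\leq C\big(1+\log_+\frac1{|\zeta|}\big)(1+|\zeta|)^{\nu-\frac12}e^{-\Re\zeta}$.
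\item[(B2)] For $|\zeta|\leq1$ we have $\Ic=1+O(|\zeta|^c)$. Also $\Kc=\frac1{2\kappa}+O(|\zeta|^c)$ if $\kappa>0$, and $p\Kc=-\log\zeta+\mathrm{const}+O(|\zeta|^c)$ if $\kappa=0$. One may apply $\zeta\partial_\zeta$ to these expansions.
\item[(B3)] For $\zeta=i|\zeta|$, the value $\Ic(\zeta)$ is real and $\overline\Kc-\Kc=\frac{\pi i\,(|\zeta|/2)^{2\nu}}{p\,\Gamma(1+\nu)^2}\,\Ic$. If $\kappa=0$, then $p\Kc+\Ic\log\zeta$ is bounded on this ray.
\item[(B4)] Let $\zeta=\sqrt\alpha\,e^{pz}/p$. As functions of $z$, both $\phi=e^{\kappa z}\Ic(\zeta)$ and $\psi=e^{-\kappa z}\Kc(\zeta)$ solve $f''=(\kappa^2+\alpha e^{2pz})f$, and $[\psi,\phi]=1$. Here $[f_1,f_2]=f_1f_2'-f_1'f_2$.
\item[(B5)] For $\Re\alpha>0$ we have $\psi(z)=\int_0^\infty e^{-\alpha A}\mu_z(A)\dd A$, where
\[
\mu_z(A)=c_\kappa\,e^{\kappa z}A^{-1-\nu}e^{-\tau/A},\qquad\tau=\frac{e^{2pz}}{4p^2},\qquad c_\kappa=\frac{(2p)^{-2\nu-1}}{\Gamma(1+\nu)} .
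\]
\end{itemize}

\section{The Hyperbolic Factors}\label{sec:one}

In this section $H$ is $N\times\R$ with the product $(x,z)(x',z')=(x\,\delta_{e^{pz}}x',z+z')$, identity $o$, and operator $\Delta_H=\partial_z^2-e^{2pz}\Lc$. For $w=(x,z)$ and $w'=(x',z')$ we put $y=(x')^{-1}x$, and we let $\tau,\tau'$ correspond to $z,z'$ as in (B5). The function
\[
d(w',w)=\frac1p\log\frac{|y|^2/4+\tau+\tau'}{\sqrt{\tau\tau'}}\ \geq\ \max\Big\{|z-z'|,\frac{\log2}p\Big\}
\]
is left-invariant, and tends to infinity exactly when $(w')^{-1}w$ does. If $N=\R$, then $H$ is the hyperbolic plane of curvature $-p^2$ and $e^{pd}=2\cosh(p\operatorname{dist})$.

\begin{definition}
For $(y,\tau)\in N\times[0,\infty)$ other than $(e,0)$, and for $\xi\in N$, let
\begin{gather*}
\Theta(y,\tau)=c_\kappa\int_0^\infty A^{-1-\nu}e^{-\tau/A}h_A(y)\dd A,\qquad P_\xi(w)=e^{\kappa z}\,\Theta(\xi^{-1}x,\tau),\\
Q(w',w)=\int_NP_\xi(w')P_\xi(w)\dd\xi .
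\end{gather*}
\end{definition}

The function $\Theta$ is positive and continuous, and $\Theta(\delta_ry,r^2\tau)=r^{-D-2\nu}\Theta(y,\tau)$. For $N=\R^n$ it equals $c_\kappa(4\pi)^{-n/2}\Gamma(\nu+\frac n2)(|y|^2/4+\tau)^{-\nu-n/2}$, so that $P_\xi$ is a classical Poisson kernel; for general $N$ compare \cite{ST}.

A computation gives $(\partial_z^2-\kappa^2)\mu_z=e^{2pz}\partial_A\mu_z$, and integration by parts then shows that $\Delta_HP_\xi=\kappa^2P_\xi$. By the semigroup law,
\begin{equation}\label{eq:Q}
Q(w',w)=\int_0^\infty\!\!\int_0^\infty\mu_z(A)\,\mu_{z'}(A')\,h_{A+A'}(y)\dd A\dd A' .
\end{equation}
This is finite and continuous by \eqref{eq:gauss}. So $Q$ is a positive solution of $\Delta_Hf=\kappa^2f$ in each variable, on the whole of $H$. We also note that
\begin{equation}\label{eq:mass}
\int_NP_\xi(w)\dd\xi=\int_0^\infty\mu_z(A)\dd A=\frac{e^{-\kappa z}}{2\kappa},
\end{equation}
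which means $+\infty$ if $\kappa=0$.

\begin{theorem}\label{thm:Q}
Let $\chi=\kappa^{-1}\cosh\kappa(z-z')$ if $\kappa>0$, and $\chi=d(w',w)$ if $\kappa=0$. Then
\[
Q(w',w)\sim\chi\,\Theta(y,\tau+\tau')\qquad\text{as }d(w',w)\to\infty,
\]
and the two sides are comparable on $H\times H$.
\end{theorem}

\begin{proof}
The quotient of the two sides is positive, continuous, symmetric and left-invariant. So it suffices to prove the first assertion, and we may assume that $|y|^2/4+\tau+\tau'=1$ and $\tau'\leq\tau$. Then $\tau'\to0$. Passing to a subsequence, we may also assume that $(y,\tau)\to(y_*,\tau_*)\neq(e,0)$.

Put $M(z')=\int_0^1\mu_{z'}$. Then $M(z')\sim e^{-\kappa z'}/(2\kappa)$ if $\kappa>0$, and $M(z')\sim\frac1{2p}\log\frac1{\tau'}$ if $\kappa=0$. In both cases $\mu_{z'}(A')/M(z')\leq o(1)\,(A')^{-1-\nu}$. Hence, for each $A>0$, the restriction of $\mu_{z'}/M(z')$ to $(0,A)$ converges weakly to the unit mass at $0$. Its total mass is eventually at most $1+\log_+A$, for all $A$ at once.

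We apply dominated convergence in $A$, with the majorant $C(1+\log_+A)A^{-1-\nu-D/2}e^{-c/A}$. It shows that the part of \eqref{eq:Q} where $A'<A$ equals
\[
e^{\kappa z}M(z')\,[\Theta(y_*,\tau_*)+o(1)].
\]
If $\tau_*=0$, the same argument applies to the part where $A<A'$, and $e^{\kappa z}M(z')+e^{\kappa z'}M(z)\sim\chi$. If $\tau_*>0$, that part is at most $C\int_0^\infty A^{-1-2\nu-D/2}e^{-c/A}\dd A<\infty$, whereas $e^{\kappa z}M(z')\sim\chi\to\infty$.
\end{proof}

Let $\overline H=H\cup N\cup\{\infty\}$ be the one-point compactification of $N\times[-\infty,+\infty)$, where $N$ is identified with $N\times\{-\infty\}$. For $N=\R$ it is the closed hyperbolic disc.

\begin{corollary}\label{cor:Phi}
Fix $w'\in H$ and put
\[
\Phi(w',w)=\frac{Q(w',w)}{Q(o,w)}\,\frac{\cosh\kappa z}{\cosh\kappa(z-z')}.
\]
Then $\Phi(w',w)\to e^{-\kappa z'}P_\xi(w')/P_\xi(o)$ as $w\to\xi\in N$, and $\Phi(w',w)\to1$ as $w\to\infty$ in $\overline H$.
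\end{corollary}

\begin{proof}
The difference $d(w',w)-d(o,w)$ is bounded. So Theorem~\ref{thm:Q} gives
\[
\Phi(w',w)\sim\frac{\Theta(y,\tau+\tau')}{\Theta(x,\tau+(2p)^{-2})}.
\]
The first limit follows by continuity. For the second, use homogeneity to rescale $|x|^2+\tau$ to $1$, and then uniform continuity.
\end{proof}

\begin{lemma}\label{lem:distinct}
No two of the functions $P_\xi$, $\xi\in N$, and $Q(\cdot,w)$, $w\in H$, are proportional. Each of them tends to $0$ at infinity on every level set $N\times\{z'\}$.
\end{lemma}

\begin{proof}
The last assertion follows from the homogeneity of $\Theta$ and Theorem~\ref{thm:Q}. Let $w'=(\xi,z')$ with $z'\to-\infty$. Then $P_\xi(w')=c\,e^{-(\kappa+pD)z'}$, while all the other functions are $O(|z'|e^{-\kappa z'})$. So $P_\xi$ is proportional to none of the others.

Suppose that $Q(\cdot,w)=\theta\,Q(\cdot,\tilde w)$ with $\theta>0$ and $\tilde w=(\tilde x,\tilde z)$. Then
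\[
\int_N\big(P_\xi(w)-\theta P_\xi(\tilde w)\big)^2\dd\xi=Q(w,w)-2\theta Q(w,\tilde w)+\theta^2Q(\tilde w,\tilde w)=0 .
\]
Letting $\xi\to\infty$ in $P_\xi(w)=\theta P_\xi(\tilde w)$ gives $e^{\kappa z}=\theta e^{\kappa\tilde z}$. Thus $\Theta(\xi^{-1}x,\tau)=\Theta(\xi^{-1}\tilde x,\tilde\tau)$ for all $\xi$. Since $\sup\Theta(\cdot,\tau)=c\,\tau^{-\nu-D/2}$, we get $\tau=\tilde\tau$. A positive function on $N$ which vanishes at infinity is not invariant under a nontrivial translation, so $x=\tilde x$.
\end{proof}

\section{Sol-type Groups}\label{sec:two}

Let $H_1$ and $H_2$ be the groups of Section~\ref{sec:one} associated with $(N_1,p)$ and $(N_2,q)$. The objects attached to them carry the index $1$ or $2$; in particular $\nu_1=\kappa/p$ and $\nu_2=\kappa/q$. The maps
\[
\pi_1(g)=(x_1,z),\qquad\pi_2(g)=(x_2,-z)
\]
are homomorphisms from $S$ onto $H_1$ and $H_2$, and $\Delta(f\circ\pi_j)=(\Delta_{H_j}f)\circ\pi_j$. We abbreviate $d_j=d_j(\pi_jg',\pi_jg)$ and $Q_j=Q_j(\pi_jg',\pi_jg)$. Note that $(g')^{-1}g\to\infty$ if and only if $d_1+d_2\to\infty$.

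\begin{theorem}\label{thm:main}
As $(g')^{-1}g\to\infty$ in $S$,
\[
G(g',g)=\Lambda\,Q_1Q_2\,[1+o(1)],\qquad
\Lambda=\begin{cases}
\dfrac{4\kappa^3}{\cosh\kappa(z-z')}&\text{if }\kappa>0,\\[3mm]
\dfrac4{(d_1+d_2)^3}\Big(1+\dfrac{(z-z')^2}{d_1d_2}\Big)&\text{if }\kappa=0.
\end{cases}
\]
In cases \textbf{I} and \textbf{II}, with $b$ fixed, the relative error is $O(1/(d_1+d_2))$.
\end{theorem}

For $N=\R$, $p=1$ and $\kappa=0$ one has $\Theta(y,\tau+\tau')=\frac12e^{-(d+z+z')/2}$. So Theorems~\ref{thm:Q} and~\ref{thm:main} give \eqref{eq:sol}.

\subsection{The Change of Contour}
Until the end of case \textbf{II} we assume $z\geq z'$ and \eqref{eq:cond}, and constants may depend on $b$. Left translation of both points by an element of height $\sigma$ multiplies both $G$ and $Q_1Q_2$ by $e^{(qD_2-pD_1)\sigma}$. It preserves $\Lambda$ and \eqref{eq:cond}. We may therefore assume that, for some $L$,
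\[
|y_1|=e^{pL},\qquad|y_2|=e^{qL},\qquad-L-b\leq z'\leq z\leq L+b .
\]
Then
\begin{equation}\label{eq:dj}
d_1=2L-z-z'+O(1),\qquad d_2=2L+z+z'+O(1),
\end{equation}
so $L\to\infty$. Put $\widehat Q_1=e^{pD_1L}Q_1$, $\widehat Q_2=e^{qD_2L}Q_2$, $\widehat G=e^{(pD_1+qD_2)L}G$ and $E=e^{\kappa(z-z')}\geq1$. By Theorem~\ref{thm:Q},
\begin{equation}\label{eq:size}
\widehat Q_j\asymp e^{-2\kappa L}E\quad\text{if }\kappa>0,\qquad\widehat Q_j\asymp d_j\quad\text{if }\kappa=0 .
\end{equation}

For $|\arg\alpha|,|\arg\beta|\leq\pi$ and $\sigma\in\R$ define
\begin{align*}
V_1&=\alpha e^{2p(\sigma-L)},&\zeta_1&=\sqrt\alpha\,e^{p(\sigma-L)}/p,&\phi_1&=e^{\kappa\sigma}\Ic_1,&\psi_1&=e^{-\kappa\sigma}\Kc_1,\\
V_2&=\beta e^{-2q(\sigma+L)},&\zeta_2&=\sqrt\beta\,e^{-q(\sigma+L)}/q,&\phi_2&=e^{-\kappa\sigma}\Ic_2,&\psi_2&=e^{\kappa\sigma}\Kc_2 .
\end{align*}
From now on $\Ic_j$ and $\Kc_j$ are evaluated at $\zeta_j$ and regarded as functions of $\sigma$. The reflection $\sigma\mapsto-\sigma$ exchanges the roles of the two indices. We also use the weights
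\[
m_1=e^{\kappa\sigma+\Re\zeta_1}(1+|\zeta_1|)^{-\nu_1},\qquad m_2=e^{-\kappa\sigma+\Re\zeta_2}(1+|\zeta_2|)^{-\nu_2}.
\]
The first is nondecreasing in $\sigma$, and the second is nonincreasing.

For $\Re\alpha,\Re\beta>0$ let
\[
R(\alpha,\beta)=\int\exp\Big(-\int_0^T(V_1+V_2)(Z)\Big)\dd\mathbb{W},\qquad F_j=\psi_j(z)\psi_j(z').
\]
By the Feynman--Kac formula, for positive $\alpha,\beta$ the number $R$ is the value at $(z',z)$ of the Green function of
\begin{equation}\label{eq:ode}
-f''+(\kappa^2+V_1+V_2)f=0 .
\end{equation}
In general $|R|$ is at most the Green function for the potential $\Re V_1$ alone, which is $\psi_1(z)\phi_1(z')$ evaluated at $\Re\alpha$. By (B1) and the monotonicity of $m_1$, we get
\begin{equation}\label{eq:apriori}
|R|\leq C\big(L+\big|\log|\alpha|\big|\big)\quad\text{on }\gamma\times\gamma,\qquad|F_1|\leq e^{CL}\big(1+\big|\log|\alpha|\big|\big)^2\quad\text{on }\gamma,
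\end{equation}
and likewise for $F_2$.

Let $r_j$ be the function of Lemma~\ref{lem:res} for the point $\delta_{1/|y_j|}y_j$. We insert that lemma into \eqref{eq:green} and \eqref{eq:Q} and use (B5). The bounds just obtained justify Fubini's theorem, and we find
\begin{equation}\label{eq:contour}
\widehat G=\frac1{(2\pi i)^2}\int_\gamma\int_\gamma r_1(\alpha)r_2(\beta)R(\alpha,\beta)\dd\alpha\dd\beta,\qquad\widehat Q_j=\frac1{2\pi i}\int_\gamma r_jF_j .
\end{equation}

We want to fold both contours onto the negative axis. To do so we continue $R$ to $\Omega\times\Omega$, where
\[
\Omega=\{\alpha:\ e^{-L^2}\leq|\alpha|\leq L^4,\ |\arg\alpha|\leq\pi\}
\]
and the two sides of the cut are kept distinct. We write $\eps$ for $e^{-cL}$; since $c$ may decrease, $\eps$ absorbs powers of $L$. The words \emph{on the cuts} will mean that $\alpha=se^{i\pi}$ and $\beta=te^{i\pi}$, with $s$ and $t$ in the interval $J_L=[e^{-L^2},L^4]$. On the cuts, (B3) reads
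\begin{equation}\label{eq:omega}
\overline{\psi_j}-\psi_j=2\pi i\,\omega_j\phi_j,\qquad
\omega_1=\frac{(s/4p^2)^{\nu_1}e^{-2\kappa L}}{2p\,\Gamma(1+\nu_1)^2},\qquad
\omega_2=\frac{(t/4q^2)^{\nu_2}e^{-2\kappa L}}{2q\,\Gamma(1+\nu_2)^2}.
\end{equation}

\begin{lemma}\label{lem:ode}
Let $L$ be large. Equation \eqref{eq:ode} has solutions $u,v$, continuous in $(\alpha,\beta)\in\Omega\times\Omega$ and holomorphic in its interior, with the following properties. Put $W=[u,v]$, and let $\iota=0$ if $\kappa>0$ and $\iota=1$ if $\kappa=0$.
\begin{itemize}
\item[1.] On $[0,\infty)$ we have $u=\psi_1+O(\eps/m_1)$ and $v=W\phi_1-\iota\psi_1+O(\eps m_1)$. On $(-\infty,0]$ we have $v=\psi_2+O(\eps/m_2)$ and $u=W\phi_2-\iota\psi_2+O(\eps m_2)$.
\item[2.] If $\kappa>0$, then $W=\frac1{2\kappa}+O(\eps)$. If $\kappa=0$, then $W=2L-\frac{\log\alpha}{2p}-\frac{\log\beta}{2q}+O(1)$, and so $\Re W\geq L$.
\item[3.] The formula $R=u(z)v(z')/W$ continues $R$ to $\Omega\times\Omega$, where $|R|\leq L^C$.
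\item[4.] On the cuts, $[u,\bar u]=2\pi i\omega_1$ and $[\bar v,v]=2\pi i\omega_2$. Moving $\alpha$ to the other side of its cut replaces $(u,v)$ by $(\bar u,v)$. Moving $\beta$ replaces $(u,v)$ by $(u,\bar v)$, and moving both replaces it by $(\bar u,\bar v)$.
\end{itemize}
\end{lemma}

\begin{proof}
On $[0,\infty)$ we treat $U=V_2$ as a perturbation. With $n=(1+|\zeta_1|)^{-1/2}$, we have there
\begin{equation}\label{eq:pert}
|\phi_1|\leq Cn\,m_1,\qquad|\psi_1|\leq CL^2n/m_1,\qquad m_1\geq m_1(0)\asymp1,\qquad\int_0^\infty n^2|U|=O(\eps).
\end{equation}
Put $k(\sigma,\sigma')=\psi_1(\sigma)\phi_1(\sigma')-\phi_1(\sigma)\psi_1(\sigma')$. For $0\leq\sigma\leq\sigma'$,
\[
|k(\sigma,\sigma')|=|k(\sigma',\sigma)|\leq CL^2n(\sigma)n(\sigma')\,m_1(\sigma')/m_1(\sigma).
\]
Define $u$ on $[0,\infty)$ by
\begin{equation}\label{eq:volterra}
u(\sigma)=\psi_1(\sigma)+\int_\sigma^\infty k(\sigma,\sigma')U(\sigma')u(\sigma')\dd\sigma' .
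\end{equation}
The integral operator has norm $O(\eps)$ for the norm $\sup|u|m_1/n$. So there is a unique solution of finite norm. It is given by a uniformly convergent Neumann series, and hence has the required dependence on $(\alpha,\beta)$. It solves \eqref{eq:ode} by (B4), and it satisfies $u=\psi_1+O(\eps n/m_1)$ and $u'(0)=\psi_1'(0)+O(\eps)$. We extend $u$ to $\R$ as a solution of \eqref{eq:ode}, and we construct $v$ symmetrically, starting from $\psi_2$ on $(-\infty,0]$.

Since $\zeta_j(0)=O(\eps)$, (B2) gives the following values at $\sigma=0$, up to errors $O(\eps)$:
\[
\begin{array}{c|ccc}
&(u,u')\text{ and }(\psi_1,\psi_1')&(v,v')&(\phi_1,\phi_1')\\\hline
\kappa>0&(\frac1{2\kappa},-\frac12)&(\frac1{2\kappa},\frac12)&(1,\kappa)\\[1mm]
\kappa=0&(\psi_1(0),-1)&(\psi_2(0),1)&(1,0)
\end{array}
\]
For $\kappa=0$ we have $\psi_1(0)=L-\frac{\log\alpha}{2p}+O(1)$ and $\psi_2(0)=L-\frac{\log\beta}{2q}+O(1)$. This proves~2.

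The table also gives $[\psi_1,v](0)=W+O(\eps)$ and $[v,\phi_1](0)=-\iota+O(\eps)$. For $\sigma\geq0$,
\[
v(\sigma)=[\psi_1,v](0)\,\phi_1(\sigma)+[v,\phi_1](0)\,\psi_1(\sigma)-\int_0^\sigma k(\sigma,\sigma')U(\sigma')v(\sigma')\dd\sigma' .
\]
This integral operator has norm $O(\eps)$ for the norm $\sup|v|/(nm_1)$, and the first two terms have norm at most $L^C$. This proves 1 on $[0,\infty)$, and the other half-line is symmetric.

For positive $\alpha,\beta$, the function $u$ vanishes at $+\infty$ and $v$ vanishes at $-\infty$. Hence $R=u(z)v(z')/W$ for such parameters, and by analyticity whenever $\alpha,\beta\in\Omega$ have positive real parts. Let $m$ equal $m_1$ on $[0,\infty)$ and $1/m_2$ on $(-\infty,0)$. Then $|u|\leq L^C/m$, $|v|\leq L^Cm$ and $m(z')\leq Cm(z)$. This proves~3.

On the cuts, the kernel $kU$ in \eqref{eq:volterra} is real, and it is the same on both sides of either cut. Only the term $\psi_1$ changes, into $\overline{\psi_1}$, when $\alpha$ changes side. With the symmetric fact for $v$, this gives the last assertions of~4. Finally, \eqref{eq:volterra} shows that $u=a_1\psi_1+a_2\phi_1$ and $u'=a_1\psi_1'+a_2\phi_1'$, where
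\[
a_1=1+\int_\sigma^\infty\phi_1Uu\to1,\qquad a_2=-\int_\sigma^\infty\psi_1Uu\to0\qquad\text{as }\sigma\to+\infty .
\]
The Wronskian $[u,\bar u]$ is constant, and so are the Wronskians of $\psi_1,\overline{\psi_1},\phi_1$ with one another. Therefore $[u,\bar u]=[\psi_1,\overline{\psi_1}]=2\pi i\omega_1$ by \eqref{eq:omega}. The formula for $v$ follows by reflection, which changes the sign of Wronskians.
\end{proof}

For a function $F$ on $\Omega$ define its jump by $\Jc F(s)=\frac1{2\pi i}\big[F(se^{-i\pi})-F(se^{i\pi})\big]$. We write $\Jc_1$ and $\Jc_2$ for the jumps in $\alpha$ and in $\beta$.

\begin{lemma}\label{lem:fold}
We have
\[
\widehat G-\Lambda\widehat Q_1\widehat Q_2=\int_{J_L}\int_{J_L}r_1(-s)r_2(-t)\big[\Jc_2\Jc_1R-\Lambda\,\Jc F_1\,\Jc F_2\big]\dd s\dd t+O(e^{-cL^2}).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:res} and \eqref{eq:apriori}, replacing $\gamma$ by $\gamma\cap\Omega$ in \eqref{eq:contour} produces an error $O(e^{-cL^2})$. Now rotate the two remaining segments within $\Omega$ onto the two sides of the cut, first in $\alpha$ and then in $\beta$. This adds arcs of radii $e^{-L^2}$ and $L^4$. The integral of $|r_j|$ is $O(e^{-cL^2})$ over these arcs and $O(1)$ over the segments. Since $R$ and $F_j$ are at most $e^{CL}$ throughout, the terms involving an arc contribute $O(e^{-cL^2})$.

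Thus $\widehat G$ equals the integral of $r_1r_2\,\Jc_2\Jc_1R$, and $\widehat Q_j$ equals that of $r_j\,\Jc F_j$, up to $O(e^{-cL^2})$. The lemma follows, because $\Lambda$ is bounded and $\widehat Q_j\leq CL$ by \eqref{eq:size}.
\end{proof}

\begin{lemma}\label{lem:jump}
On the cuts, with $W_*=[u,\bar v]$,
\[
\Jc_2\Jc_1R=\frac{\omega_1\omega_2}{|W|^2}\left(\frac{v(z)\,\bar u(z')}{\overline{W_*}}+\frac{u(z)\,\bar v(z')}{W_*}\right).
\]
\end{lemma}

\begin{proof}
The functions $u,\bar u,v,\bar v$ solve the same equation, and any three solutions satisfy
\[
[f_1,f_2]f_3+[f_2,f_3]f_1+[f_3,f_1]f_2=0 .
\]
Hence, by part 4 of Lemma~\ref{lem:ode},
\[
\Jc_1R=\frac{v(z')}{2\pi i}\left(\frac{\bar u(z)}{[\bar u,v]}-\frac{u(z)}{[u,v]}\right)=\omega_1\,\frac{v(z)}{[u,v]}\,\frac{v(z')}{[\bar u,v]} .
\]
On the other side of the cut in $\beta$, the same formula holds with $\bar v$ in place of $v$. The three-term identity also gives
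\[
\frac{\bar v}{[u,\bar v]}-\frac v{[u,v]}=\frac{2\pi i\,\omega_2\,u}{W\,W_*},\qquad
\frac{\bar v}{[\bar u,\bar v]}-\frac v{[\bar u,v]}=\frac{2\pi i\,\omega_2\,\bar u}{\overline W\,\overline{W_*}} .
\]
Changing one factor at a time, we obtain
\[
\Jc_2\Jc_1R=\omega_1\omega_2\left(\frac{v(z)}{W}\,\frac{\bar u(z')}{\overline W\,\overline{W_*}}+\frac{u(z)}{W\,W_*}\,\frac{\bar v(z')}{\overline W}\right).\qedhere
\]
\end{proof}

The small factor $\omega_1\omega_2$ is now explicit, so rough approximations of $u$ and $v$ will suffice. Write $O_*(X)$ for a quantity bounded by $C(2+s+t+|\log s|+|\log t|)^CX$. If $X$ does not depend on $s$ and $t$, then Lemma~\ref{lem:res} and \eqref{eq:omega} give
\begin{equation}\label{eq:integrate}
\int_{J_L}\int_{J_L}r_1(-s)r_2(-t)\,\omega_1\omega_2\,O_*(X)\dd s\dd t=O(e^{-4\kappa L}X).
\end{equation}
On the cuts and for $|\sigma|\leq L+b$, the number $\zeta_1$ is imaginary and $|\zeta_1|\leq C\sqrt s$. By (B1)--(B3), $\Ic_1$ is real and bounded, and
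\begin{align}
\Ic_1&=1+O_*(e^{-c(L-\sigma)}),\qquad\Kc_1=\tfrac1{2\kappa}+O_*(e^{-c(L-\sigma)})&&\text{if }\kappa>0,\label{eq:kpos}\\
\Kc_1&=(L-\sigma)\,\Ic_1+O_*(1)&&\text{if }\kappa=0.\label{eq:kzero}
\end{align}
The same holds for the index $2$, with $L+\sigma$ in place of $L-\sigma$. Let $\ell(\sigma)=1$ if $\kappa>0$, and $\ell(\sigma)=1+|L-\sigma|$ if $\kappa=0$. Then $\Kc_1=O_*(\ell(\sigma))$ and $\Kc_2=O_*(\ell(-\sigma))$.

\begin{lemma}\label{lem:uv}
On the cuts, for $|\sigma|\leq L+b$,
\[
u=e^{-\kappa\sigma}\big[\Kc_1\Ic_2+O_*(\ell(\sigma)/L)\big],\qquad v=e^{\kappa\sigma}\big[\Ic_1\Kc_2+O_*(\ell(-\sigma)/L)\big].
\]
\end{lemma}

\begin{proof}
By symmetry let $\sigma\geq0$. Then $\Ic_2=1+O(\eps)$, $m_1\leq e^{\kappa\sigma}$ and $1/m_1=O_*(e^{-\kappa\sigma})$. So the formula for $u$ follows from part 1 of Lemma~\ref{lem:ode}. If $\kappa>0$, so does the formula for $v$, because both $W$ and $\Kc_2$ equal $\frac1{2\kappa}+O(\eps)$. If $\kappa=0$, then $W=2L+O_*(1)$, and \eqref{eq:kzero} gives
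\[
v=W\Ic_1-\Kc_1+O(\eps)=(L+\sigma)\Ic_1+O_*(1)=\Ic_1\Kc_2+O_*(1).
\]
This is enough, since $\ell(-\sigma)\geq L$.
\end{proof}

Finally, put
\begin{align*}
X_1&=\Ic_1(z)\overline{\Kc_1(z')},&Y_1&=\Kc_1(z)\Ic_1(z'),\\
X_2&=\Kc_2(z)\Ic_2(z'),&Y_2&=\Ic_2(z)\overline{\Kc_2(z')},
\end{align*}
and $\Sigma_j=EX_j+E^{-1}Y_j$. By \eqref{eq:omega},
\begin{equation}\label{eq:JF}
\Jc F_j=\omega_j\big[\phi_j(z)\overline{\psi_j(z')}+\psi_j(z)\phi_j(z')\big]=\omega_j\Sigma_j .
\end{equation}
By Lemma~\ref{lem:uv}, the principal parts of $v(z)\bar u(z')$ and $u(z)\bar v(z')$ are $EX_1X_2$ and $E^{-1}Y_1Y_2$. Their sum is related to \eqref{eq:JF} by the identity
\begin{equation}\label{eq:alg}
EX_1X_2+E^{-1}Y_1Y_2=\frac{\Sigma_1\Sigma_2+(X_1-Y_1)(X_2-Y_2)}{E+E^{-1}} .
\end{equation}
Note that $W_*$ is the value of $W$ at $(se^{i\pi},te^{-i\pi})$, so part 2 of Lemma~\ref{lem:ode} applies to it too.

\subsection{I. Estimates for $\kappa>0$}
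\begin{proof}[Proof of Theorem~\ref{thm:main} in case \textbf{I}]
Both $W$ and $W_*$ equal $\frac1{2\kappa}+O(\eps)$. Lemmata~\ref{lem:jump} and~\ref{lem:uv} therefore give
\[
\Jc_2\Jc_1R=(2\kappa)^3\omega_1\omega_2\big[EX_1X_2+E^{-1}Y_1Y_2+O_*(E/L)\big].
\]
By \eqref{eq:kpos} we have $X_1-Y_1=O_*(e^{-c(L-z)})$ and $X_2-Y_2=O_*(e^{-c(L+z')})$, where we may take $c\leq2\kappa$. The product of these two differences is thus $O_*(E^2e^{-2cL})$. Since $\Lambda=(2\kappa)^3/(E+E^{-1})$, formulae \eqref{eq:JF} and \eqref{eq:alg} yield
\[
\Jc_2\Jc_1R-\Lambda\,\Jc F_1\,\Jc F_2=\omega_1\omega_2\,O_*(E/L).
\]
By Lemma~\ref{lem:fold} and \eqref{eq:integrate}, $\widehat G-\Lambda\widehat Q_1\widehat Q_2=O(e^{-4\kappa L}E/L)$. On the other hand $\Lambda\widehat Q_1\widehat Q_2\asymp e^{-4\kappa L}E$ by \eqref{eq:size}.
\end{proof}

\subsection{II. Estimates for $\kappa=0$}
\begin{proof}[Proof of Theorem~\ref{thm:main} in case \textbf{II}]
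Both $W$ and $W_*$ equal $2L+O_*(1)$ and have modulus at least $L$. So their inverses equal $(2L)^{-1}[1+O_*(1/L)]$. By \eqref{eq:dj} we have $\ell(z),\ell(z')\leq Cd_1$ and $\ell(-z),\ell(-z')\leq Cd_2$. Lemmata~\ref{lem:jump} and~\ref{lem:uv} give
\[
\Jc_2\Jc_1R=\frac{\omega_1\omega_2}{(2L)^3}\big[X_1X_2+Y_1Y_2+O_*(d_1d_2/L)\big].
\]
From \eqref{eq:kzero} and \eqref{eq:dj}, for $j=1,2$,
\[
\Sigma_j=d_j\,\Ic_j(z)\Ic_j(z')+O_*(1),\qquad X_j-Y_j=(z-z')\,\Ic_j(z)\Ic_j(z')+O_*(1).
\]
As $0\leq z-z'\leq d_j$, it follows that $X_j-Y_j=(z-z')\Sigma_j/d_j+O_*(1)$. Hence
\[
(X_1-Y_1)(X_2-Y_2)=\frac{(z-z')^2}{d_1d_2}\,\Sigma_1\Sigma_2+O_*(1+z-z').
\]
Now $d_1+d_2=4L+O(1)$, so that $1+z-z'\leq C\min(d_1,d_2)\leq Cd_1d_2/L$ and
\[
\frac1{2(2L)^3}=\frac4{(d_1+d_2)^3}\,[1+O(1/L)].
\]
Using \eqref{eq:JF}, and \eqref{eq:alg} with $E=1$, we obtain
\[
\Jc_2\Jc_1R-\Lambda\,\Jc F_1\,\Jc F_2=\omega_1\omega_2\,O_*(d_1d_2L^{-4}).
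\]
By Lemma~\ref{lem:fold} and \eqref{eq:integrate}, $\widehat G-\Lambda\widehat Q_1\widehat Q_2=O(d_1d_2L^{-4})$. On the other hand $\Lambda\widehat Q_1\widehat Q_2\asymp d_1d_2L^{-3}$ by \eqref{eq:size}.
\end{proof}

\subsection{III. Estimates for Small Horizontal Displacements}
\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
Let $z\geq z'$ and fix $\eta\in(0,1)$. Choose $k_j\in N_j$ with $|k_j|=2\eta$. If $|y_1|<\eta e^{pz}$, replace $g$ by $g\,(k_1,e,0)$; the new $|y_1|$ lies between $\eta e^{pz}$ and $3\eta e^{pz}$. If $|y_2|<\eta e^{-qz'}$, replace $g'$ by $g'(e,k_2,0)$; the new $|y_2|$ lies between $\eta e^{-qz'}$ and $3\eta e^{-qz'}$.

The new pair satisfies \eqref{eq:cond} with $b$ depending only on $\eta$, so for it $G/(\Lambda Q_1Q_2)\to1$. The replacements change $d_1$ and $d_2$ by $O(\eta^2)$, and hence $\Lambda$ by a factor $1+O(\eta^2)$. By Lemma~\ref{lem:harnack}, they change $G$, $Q_1$ and $Q_2$ by factors which tend to $1$ as $\eta\to0$, uniformly for $(g')^{-1}g$ outside a fixed compact set. Letting $\eta\to0$ finishes the proof.
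\end{proof}

\subsection{Arbitrary Left-invariant Metrics on $\Sol(p,q)$}
Let $N_1=N_2=\R$ and take any left-invariant metric. Since $\operatorname{ad}\partial_z$ is invertible on the ideal $\R^2$, an inner automorphism carries the normal of this ideal to a multiple of $\partial_z$. We then rescale the three coordinates, which multiplies $p$ and $q$ by a common factor. The Laplace--Beltrami operator becomes $\Delta_\rho+(q-p)\partial_z$, where
\[
\Delta_\rho=\Delta+2\rho\,e^{(p-q)z}\partial_{x_1}\partial_{x_2},\qquad|\rho|<1 .
\]

\begin{theorem}\label{thm:metric}
Theorem~\ref{thm:main} holds for the Green kernel of $\kappa^2-\Delta_\rho$, with the same $\Lambda$, $Q_1$ and $Q_2$.
\end{theorem}

\begin{proof}
The operator $\Delta_\rho$ is symmetric and left-invariant, and it acts as $\Delta$ on functions of $\pi_1$ or of $\pi_2$. So case \textbf{III} is unchanged. In the other cases, after reflections which at most change the sign of $\rho$, we may assume $y_1=e^{pL}$ and $y_2=e^{qL}$.

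Given $Z$, the horizontal displacement is Gaussian. Its density at $(y_1,y_2)$, multiplied by $e^{(p+q)L}$, is
\[
\frac1{4\pi^2}\int_{\R^2}e^{i(\xi_1+\xi_2)}\exp\Big(-\int_0^T(V_1+V_0+V_2)(Z)\Big)\dd\xi_1\dd\xi_2,
\]
where $\alpha=\xi_1^2$, $\beta=\xi_2^2$ and $V_0=2\rho\,\xi_1\xi_2\,e^{p(\sigma-L)-q(\sigma+L)}$. Choose $\vartheta\in(0,\pi/8]$ with $\cos2\vartheta>|\rho|$, and tilt both halves of each line of integration by the angle $\vartheta$ into the upper half-plane. This is allowed, because throughout the deformation
\begin{equation}\label{eq:coercive}
\Re(V_1+V_0+V_2)\geq(\cos2\vartheta-|\rho|)(|V_1|+|V_2|).
\end{equation}
Substitute $\xi_1=i\sqrt{-\alpha}$ and $\xi_2=i\sqrt{-\beta}$. We obtain \eqref{eq:contour} with $r_j(\alpha)=e^{-\sqrt{-\alpha}}/(2\sqrt{-\alpha})$, with the rays of $\gamma$ at angles $\pm2\vartheta$, and with $V_0$ added to the potential. The bound of Lemma~\ref{lem:res} clearly holds up to the new rays, and \eqref{eq:apriori} follows from \eqref{eq:coercive}.

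For each choice of the signs of $\arg\alpha$ and $\arg\beta$, the product $\xi_1\xi_2$ equals $\sqrt\alpha\sqrt\beta$ or $-\sqrt\alpha\sqrt\beta$. Lemma~\ref{lem:ode} holds for either choice, with $U=V_2+V_0$ on $[0,\infty)$. Indeed $|V_0|\leq C|\zeta_1\zeta_2|$, so that $n^2|U|\leq C(|\zeta_2|^2+|\zeta_2|)$ and \eqref{eq:pert} remains true. The other half-line is symmetric. On the cuts $\xi_1\xi_2=-\sqrt{st}$, whichever sides are taken. So the four potentials are again real and equal, which is all that part 4 of that lemma requires. The rest of the proof uses only the conclusions of Lemma~\ref{lem:ode}.
\end{proof}

\section{The Martin Compactification}\label{sec:martin}

In this section $G$ is the Green kernel of $\kappa^2-\Delta$ on a Sol-type group, or of $\kappa^2-\Delta_\rho$ on $\Sol(p,q)$. The Martin kernel is $\Mc(g',g)=G(g',g)/G(o,g)$. A sequence tending to infinity converges in the Martin compactification when the functions $\Mc(\cdot,g)$ converge pointwise along it, and the boundary is the set of their limits.

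A positive solution is \emph{minimal} if every smaller positive solution is proportional to it. By Martin's representation theorem, every minimal solution is proportional to a boundary point, and every positive solution is the integral of a unique finite measure on the minimal boundary points (see \cite{Br}, and \cite{Bo} for the axioms in the hypoelliptic case).

Let $\overline S_0$ be the closure of $S$ in $\overline H_1\times\overline H_2$ under the embedding $g\mapsto(\pi_1g,\pi_2g)$. Let $\overline S_+$ be its closure in $\overline H_1\times\overline H_2\times[-\infty,+\infty]$ under $g\mapsto(\pi_1g,\pi_2g,z)$.

\begin{theorem}\label{thm:martin}
The Martin compactification is $\overline S_+$ if $\kappa>0$, and $\overline S_0$ if $\kappa=0$. Up to normalisation at $o$, the limits of $\Mc(g',g)$ are the following functions of $g'$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{|l|l|l|}
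\hline
\text{Limit of }(\pi_1g,\pi_2g,z)&\text{Limit of }\Mc(g',g)&\text{Minimal}\\\hline
(\xi,\infty,-\infty),\ \xi\in N_1&P^1_\xi(\pi_1g')&\text{yes}\\
(\infty,\xi,+\infty),\ \xi\in N_2&P^2_\xi(\pi_2g')&\text{yes}\\
(w,\infty,\sigma),\ w=(x,\sigma)\in H_1&Q_1(\pi_1g',w)&\text{no}\\
(\infty,w,\sigma),\ w=(x,-\sigma)\in H_2&Q_2(\pi_2g',w)&\text{no}\\
(\infty,\infty,\sigma),\ \sigma\in\R&\cosh\kappa(z'-\sigma)&\text{exactly when }\kappa=0\\
(\infty,\infty,\pm\infty)&e^{\mp\kappa z'}&\text{exactly when }\kappa=0\\\hline
\end{array}
\]
\end{theorem}

The list of minimal functions for $\Sol(p,q)$ with its standard metric is due to \cite{BSW}. The proof below does not use it.

\begin{proof}
Fix $g'$ and let $g\to\infty$. We claim that
\begin{equation}\label{eq:M}
\Mc(g',g)\sim\frac{\cosh\kappa(z-z')}{\cosh\kappa z}\,\Phi_1(\pi_1g',\pi_1g)\,\Phi_2(\pi_2g',\pi_2g).
\end{equation}
For $\kappa>0$ this is immediate from Theorems~\ref{thm:main} and~\ref{thm:metric}. For $\kappa=0$ we must also check that $\Lambda(g',g)\sim\Lambda(o,g)$. Replacing $g'$ by $o$ changes $z-z'$, $d_1$ and $d_2$ by $O(1)$. Suppose for instance that $d_1\geq d_2$. The ratio $|z-z'|/d_1$ is at most $d_2/d_1$ and changes by $O(1/d_1)$. The ratio $|z-z'|/d_2$ stays in $[0,1]$ and changes by $O(1/d_2)$. Their product therefore changes by $O(1/d_1)=o(1)$, which proves \eqref{eq:M}.

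The first column of the table lists all points of $\overline S_+\setminus S$. Indeed, $z\to-\infty$ forces $\pi_2g\to\infty$, and $z\to+\infty$ forces $\pi_1g\to\infty$; if $z$ stays bounded, then $x_1$ or $x_2$ tends to infinity. The second column follows from \eqref{eq:M} and Corollary~\ref{cor:Phi}.

By Lemma~\ref{lem:distinct}, the functions in the first and third rows are pairwise nonproportional and depend nontrivially on $x_1'$. They do not depend on $x_2'$. The symmetric statement holds for the second and fourth rows. The functions in the last two rows depend only on $z'$. They are pairwise nonproportional if $\kappa>0$, and all equal to $1$ if $\kappa=0$.

So the limits of $\Mc$ separate the boundary points of $\overline S_+$ when $\kappa>0$. When $\kappa=0$ they depend only on the image in $\overline S_0$, and they separate the boundary points of $\overline S_0$. As both spaces are compact, this identifies the Martin compactification.

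It remains to justify the third column. If an integral of the functions $P^j_\xi\circ\pi_j$ against a positive continuous density were minimal, then its part over any small ball would be proportional to it. All the $P^j_\xi$ would then be proportional, contrary to Lemma~\ref{lem:distinct}. This excludes the third and fourth rows. For $\kappa>0$ it also excludes the sixth, by \eqref{eq:mass}, and the functions in the fifth row are sums of two nonproportional solutions.

Now represent $P^1_e\circ\pi_1$ by a measure on the minimal points. This function tends to $0$ as $x_1'\to\infty$, so the measure gives no mass to functions independent of $x_1'$. It is therefore carried by the first row. Hence some $P^1_\xi\circ\pi_1$ is minimal, and by translation all of them are. The second row is symmetric.

Finally let $\kappa=0$, and represent the constant function as
\[
1=\int_{N_1}P^1_\xi\circ\pi_1\dd\theta_1(\xi)+\int_{N_2}P^2_\xi\circ\pi_2\dd\theta_2(\xi)+\theta_0,
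\]
where $\theta_0=0$ unless $1$ is minimal. By uniqueness, each Radon measure $\theta_j$ is left-invariant, and so it is a multiple of Haar measure. The integral \eqref{eq:mass} is infinite, hence $\theta_1=\theta_2=0$. Thus $\theta_0=1$, and the constant function is minimal.
\end{proof}

\begin{corollary}
Give $\Sol(p,q)$ any left-invariant metric. If $\kappa=0$, in particular for harmonic functions on Sol, the Martin boundary consists of two closed discs with one boundary point in common, and the minimal boundary is the figure eight formed by their boundary circles.

If $\kappa>0$, the Martin boundary consists of two closed discs glued along a radius, with the centre of each on the boundary circle of the other. The minimal boundary is then the union of the two circles, each with one point removed.
\end{corollary}

\begin{proof}
The boundary of $\overline S_0$ is $(\overline H_1\times\{\infty\})\cup(\{\infty\}\times\overline H_2)$. In $\overline S_+$, the boundary points with second coordinate $\infty$ form the cylinder $(\R\cup\{\infty\})\times[-\infty,+\infty]$ with the circle at height $+\infty$ collapsed to a point. This is a disc. The points with first coordinate $\infty$ form a second disc, in which the circle at height $-\infty$ is collapsed. The two discs meet in the segment $\{(\infty,\infty)\}\times[-\infty,+\infty]$. The minimal points are read off from the table.
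\end{proof}

\begin{remark}
The compactification is the same for all $\kappa>0$, and a segment collapses at the bottom of the spectrum. In particular the Martin boundary is not strongly stable in the sense of Picardello and Woess (see \cite[\S1.1]{DG}).
\end{remark}

\end{document}
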